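# The sharp size of the singular set under an $L^q$ curvature bound and a one-sided Ricci bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study limits of noncollapsed $n$-manifolds with $\int|Rm|^q\le\Lambda$, assuming only an integral or Kato bound on the negative part of the Ricci curvature. We prove that the set of points with regularity scale at most $r$ has local volume at most $Cr^{2q}$, with no loss in the exponent. For $q>1$ the whole singular set satisfies $\mathcal H^{n-2q}(S)\le C\Lambda$, and for integer $q\ge2$ it is rectifiable. The main step shows that limits with vanishing $L^1$ curvature are flat orbifolds.

## 1. Introduction

Let $n\ge3$, $1\le q\le n/2$ and $p>n/2$. Let $X$ be a pointed Gromov–Hausdorff limit of complete $n$-manifolds satisfying

$$\operatorname{vol}B_r(x)\ge vr^n\quad\text{for all }x\text{ and all }r\le1,\tag{1}$$

$$\int|Rm|^q\le\Lambda.\tag{2}$$

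A point of $X$ is *regular* if $\mathbb R^n$ is a tangent cone there. The other points form the singular set $S$. We write $T_r$ for the $r$-neighbourhood of a set.

### Earlier results

- Qian [Q] proved $\dim_{\mathcal H}S\le n-2q$ when $\int|Ric_-|^p\le\lambda$, with $\mathcal H^{n-2q}(S)=0$ for non-integer $q$. Under the two-sided bound $\int|Ric|^p\le\lambda$ he bounded the Minkowski dimension by $n-2q$. His volume estimate is $C_\eta r^{2q-\eta}$ for integer $q$ and $Cr^{2q}$ otherwise.
- For $Ric\ge-(n-1)$, the Hausdorff dimension bound and results on flat tangent cones are due to Cheeger [Ch], following Cheeger–Colding–Tian [CCT]. For $q\ge 2$, their finiteness results require a Kähler structure or omit certain exceptional tangent cones.
- For $|Ric|\le n-1$, Chen–Donaldson [CD] proved an energy gap near every cone $\mathbb R^{n-k}\times\mathbb R^k/\Gamma$ with $\Gamma\neq1$ acting freely on the sphere. They also showed that $L^1$-flat limits are orbifolds. They raised the extension of the gap to lower Ricci bounds, noting that it "certainly involves significant new problems".
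- For $|Ric|\le n-1$, Jiang–Naber [JN] proved the sharp estimate $Cr^4$ without assuming (2). For $Ric\ge-(n-1)$, Cheeger–Jiang–Naber [CJN] proved rectifiability of all strata and sharp estimates for the quantitative strata.
- For $q=n/2$, Jiang–Wei [JW] obtained a bubble decomposition and diffeomorphism finiteness under a lower Ricci bound.

### Results

Let $H$ be the heat kernel, and put

$$k_t(M)=\sup_x\int_0^t\!\!\int_M H(s,x,y)\,Ric_-(y)\,dy\,ds .$$

Fix a nondecreasing function $\Theta$ with $\int_0^1\sqrt{\Theta(t)}\,dt/t<\infty$. Let $\mathcal M$ be the class of complete $n$-manifolds satisfying (1) and the *strong Kato bound* $k_t\le\Theta(t)$ for $t\le1$.

This class includes Qian's. Indeed, (1) and $\int|Ric_-|^p\le\lambda$ give $H\le Ct^{-n/2}$ for $t\le1$ [TZ, §2.2]. Hölder's inequality then gives $k_t\le Ct^{1-n/2p}$.

Define the *regularity scale* $r_\epsilon(x)$ as the supremum of those $r\in[0,1]$ for which

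$$d_{GH}(B_t(y),B_t(0^n))\le\epsilon t\quad\text{for all }y\in B_r(x),\ t\le r.$$

It is a 1-Lipschitz function. The sets $S_\epsilon=\{r_\epsilon=0\}$ are closed, and $S=\bigcup_{\epsilon>0} S_\epsilon$ by (F3) below.

**Theorem A.** Let $M\in\mathcal M$, $x\in M$ and $\mathcal E=\int_{B_2(x)}|Rm|^q$. There is $C=C(n,v,\Theta,q,\epsilon)$ such that

$$\operatorname{vol}\big(\{r_\epsilon\le r\}\cap B_1(x)\big)\le C(1+\mathcal E)\,r^{2q}\qquad\text{for all }r>0 .$$

If $q$ is not an integer, then moreover

$$\int_{B_1(x)}r_\epsilon^{-2q}\le C(1+\mathcal E).$$

**Theorem B.** Let $X$ be a limit of manifolds in $\mathcal M$ satisfying (2), and put $m=n-2q$.

1. $\mathcal H^n(T_r(S_\epsilon)\cap B_1(x))\le C(1+\Lambda)r^{2q}$. For non-integer $q$ the left side is $o(r^{2q})$.
2. If also $\int|Ric|^p\le\lambda$, then part 1 holds for $S$ itself, and Theorem A holds for the $W^{2,p}$ harmonic radius. The constants then also depend on $p,\lambda$.
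3. If $q>1$, then $\mathcal H^m(S)\le C(n,v,\Theta)\Lambda$. For non-integer $q$, $\mathcal H^m(S)=0$.
4. If $q\ge2$ is an integer, then $S$ is $m$-rectifiable. At $\mathcal H^m$-almost every point of $S$ the tangent cone is unique and equals $\mathbb R^m\times\mathbb R^{2q}/\Gamma$, with $\Gamma$ acting freely on $S^{2q-1}$.

The proofs rest on two further theorems. Call a sequence $M_i\in\mathcal M$ *null* if $k_1(M_i)\to0$. Every blow-up sequence $r_i^{-2}g_i$ with $r_i\to0$ is null. Put $N=\lfloor2^n\omega_n/v\rfloor$ and $c_0=1/(32N)$, where $\omega_n$ is the volume of the Euclidean unit ball.

**Theorem C.** Let $(M_i,x_i)\to(X,x)$ be a null sequence and $s\ge1$ an integer. Suppose $\int_{B_t(x_i)}|Rm|^s\to0$ for every $t<1$.

1. $B_{c_0}(x)$ is isometric to a ball in $\mathbb R^n/\Gamma$, where $\Gamma\subset O(n)$ and $|\Gamma|\le N$.
2. If $1\ne\gamma\in\Gamma$ has a fixed point lying over this ball, then its fixed subspace has codimension at least $2s+2$.

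For $k\ge2$ and a nontrivial finite $\Gamma\subset O(k)$ acting freely on $S^{k-1}$, put $\mathcal C_\Gamma=\mathbb R^{n-k}\times\mathbb R^k/\Gamma$, with origin $o$.

**Theorem D.** There is $c=c(n,v,\Theta,\Gamma)>0$ with the following property. Suppose that $M_i\in\mathcal M$ converge to $X$, and that $|Rm|\,d\mathrm{vol}\rightharpoonup\mathcal K\,d\mathcal H^n$ with $\mathcal K\in L^1_{loc}(X)$. If $r\le c$ and $B_{2r}(x)\subset X$ is pointed $cr$-close to $B_{2r}(o)\subset\mathcal C_\Gamma$, then

$$\mathcal H^{n-k}(S\cap B_r(x))+\int_{B_r(x)}\mathcal K^{k/2}\ge c\,r^{n-k}.$$

In particular, such a ball in a manifold of $\mathcal M$ has $\int_{B_r(x)}|Rm|^{k/2}\ge cr^{n-k}$.

### What is new

Compared with [Q], the Minkowski estimate needs no upper Ricci bound and loses nothing in the exponent. The dimension bound becomes a measure bound that is linear in $\Lambda$, together with rectifiability. The hypothesis on $Ric_-$ is also weaker.

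To my knowledge, Theorems A and B(3) for general $q$, and Theorems C and D, are new even when $Ric\ge-(n-1)$. Theorem D gives the extension proposed by Chen and Donaldson. Under a pointwise lower bound, the case $q=1$ of Theorem A and the qualitative statement B(4) are already accessible from [Ch, CJN].

Section 8 shows that the dimension $n-2q$ is attained in the Kato class for every $q<n/2$. For non-integer $q$, I do not claim that it is attained in Qian's smaller class.

## 2. Background

Let $\overline{\mathcal M}$ be the Gromov–Hausdorff closure of $\mathcal M$. It contains the tangent cones of its members. Write $G(h)=(\langle\nabla h_a,\nabla h_b\rangle)$ for the Gram matrix of a map $h$. We pass to subsequences without comment.

Facts (F1)–(F3) are the Kato versions of Cheeger–Colding theory, due to Carron, Mondello and Tewodrose. They are proved in [CMT1, CMT2] and extended to complete manifolds in [CMT3]. After a fixed rescaling we may use them for radii up to $10$.

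**(F1)** Manifolds in $\mathcal M$ satisfy $\operatorname{vol}B_r\le Cr^n$ and the $L^2$ Poincaré inequality on balls. Balls carry cutoff functions with $|\nabla\phi|^2+|\Delta\phi|\le Cr^{-2}$. The class is precompact, and volume converges to $\mathcal H^n$.

Tangent cones are metric cones, and at a regular point they are all $\mathbb R^n$. Let $S^j$ be the set where no tangent cone splits $\mathbb R^{j+1}$. Then $\dim_{\mathcal H} S^j\le j$ and $S=S^{n-2}$. The limit of a null sequence, with the measure $\mathcal H^n$, is $\mathrm{RCD}(0,n)$.

**(F2)** On spaces in $\overline{\mathcal M}$, a harmonic function $h$ on $B_r$ has Lipschitz constant at most $Cr^{-1}\sup|h|$ on $B_{r/2}$. Along a convergent sequence of spaces, bounded harmonic maps subconverge locally uniformly to a harmonic map, and their Gram matrices converge weakly.

Conversely, a Lipschitz harmonic map $h$ on a ball of the limit is, on smaller balls, a uniform limit of harmonic maps $h_i$. If $G(h)=I$, one can arrange $G(h_i)\to I$ in $L^1$. See [CMT2, §3].

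**(F3)** Suppose $M_i\ni x_i\to x$ and $x$ is regular. Then $\liminf r_\epsilon(x_i)>0$ for every $\epsilon$.

Given $\sigma>0$, multiply all metrics by a sufficiently large constant. Then for large $i$ there are harmonic maps $u_i:B_2(x_i)\to\mathbb R^n$ with $u_i(x_i)=0$, $|du_i|\le C$ and

$$\tfrac12d(y,z)^{1+\sigma}\le|u_i(y)-u_i(z)|\le2d(y,z)\qquad(y,z\in B_1(x_i)).\tag{3}$$

For each $y\in B_1(x_i)$ and $t\le1$, there is a matrix $T$ such that on $B_t(y)$ we have $|d(Tu_i)|\le C$ and the mean of $|G(Tu_i)-I|$ is at most $\sigma$. See [CMT2, Theorem 1.3 and §5], which follow [CJN].

For small $\sigma$, letting $t\to0$ and using interior elliptic estimates shows that $du_i(y)$ is invertible. So $u_i$ is a diffeomorphism from $B_1(x_i)$ onto its image.

**(F4)** Let $(X,d,\mathcal H^n)$ be $\mathrm{RCD}(0,n)$. It satisfies the Bishop–Gromov inequality and the Sobolev-to-Lipschitz property. If $\mathcal H^n(B_r(x))=\omega_nr^n$, then $B_{r/2}(x)$ is Euclidean [DG]. If $Z$ is closed, $\mathcal H^{n-1}(Z)=0$ and $y\notin Z$, then almost every point is joined to $y$ by a minimizing geodesic avoiding $Z$ ([CC, §3], [KM, Appendix A]).

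## 3. Proof of Theorem C(1)

By Hölder's inequality we may take $s=1$.

### 3.1 Regular points are flat

**Lemma 1.** Every regular point $y\in B_1(x)$ has a Euclidean neighbourhood.

*Proof.* Rescale so that (F3) applies at points $y_i\to y$ and $\int_{B_2(y_i)}|Rm|\to0$. We often omit the index $i$.

*Step 1: the Jacobian.* Let $J=|\det du|$. Bochner's formula with a cutoff gives

$$\int_{B_1}|\nabla J|^2\le C\int_{B_1}|\nabla^2u|^2\le C.$$

Let $z\in B_{1/2}$ and $r\le1/4$. By (3), the open set $u(B_r(z))$ contains a ball of radius $r^{1+\sigma}/2$. So the mean of $J$ on $B_r(z)$ is at least $2cr^{n\sigma}$. Summing the Poincaré inequality over a cover of bounded overlap gives

$$\operatorname{vol}(\{J<cr^{n\sigma}\}\cap B_{1/2})\le Cr^{2-2n\sigma}.$$

Fixing $\sigma$ small, we obtain

$$\int_{B_{1/2}}J^{-(n+5)}\,d\mathrm{vol}\le C.\tag{4}$$

Let $D=B_{1/16}(0^n)$, and identify $W=u^{-1}(D)\cap B_1$ with $D$. Then $B_{1/32}\subset W\subset B_{1/2}$ and $dx=J\,d\mathrm{vol}$.

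Write $|\cdot|_0$ for the Euclidean norm. The singular values of $du$ are bounded and have product $J$. Hence every differential form $\beta$, possibly bundle-valued, satisfies

$$|\beta|_g\le C|\beta|_0,\qquad|\beta|_0\le CJ^{-1}|\beta|_g,\qquad\int_D|\beta|_0\,dx\le C\int_W|\beta|_g\,d\mathrm{vol}.\tag{5}$$

In particular, the curvature 2-form $F$ of $TM$ satisfies $\int_D|F|_0\,dx\to0$.

*Step 2: almost parallel frames.* We use the radial gauge, as in [U]. For $z_0\in D$, take an orthonormal frame $(e_a)$ that is parallel along the Euclidean rays from $z_0$. Its connection form is

$$A(z)=\int_0^1t\,\iota_{z-z_0}F(z_0+t(z-z_0))\,dt.$$

Integrate $|A|_0$ over $(z,z_0)\in D\times D$. Change variables in $z$ when $t\ge1/2$, and in $z_0$ otherwise. This shows that for some $z_0$,

$$\int_WJ|\nabla e|\,d\mathrm{vol}\le C\int_D|A|_0\,dx\le C\int_D|F|_0\,dx\to0.$$

Let $\chi$ be a smooth cutoff equal to $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Put $V_a=\chi(J/\tau)e_a$. By (4),

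$$\int_W|\nabla V_a|\le\tau^{-1}\int_WJ|\nabla e|+C\tau^{-1}\|\nabla J\|_{2}\operatorname{vol}(W\cap\{J<2\tau\})^{1/2}\le\tau^{-1}o(1)+C\tau.$$

Let $\tau=\tau_i\to0$ slowly. Then $|V_a|\le1$, and both $\nabla V_a$ and $\langle V_a,V_b\rangle-\delta_{ab}$ tend to $0$ in $L^1(W)$.

*Step 3: the frames are almost gradients.* The matrix $E_{ab}=\langle e_a,\nabla u^b\rangle$ is bounded and has $|\det E|=J$. Moreover,

$$dE_{ab}=\sum_cA_{ac}E_{cb}+\nabla^2u^b(e_a,\cdot).$$

By (5), $E$ is bounded in $W^{1,1}(D)$, so it subconverges almost everywhere. The limit is invertible almost everywhere, by (4) and Fatou's lemma.

The coefficients of the 1-forms $V_a^\flat$ are entries of $\chi(J/\tau)E^{-1}$. They converge almost everywhere and are bounded in $L^{n+5}(D)$, so they converge in $L^{n+4}(D)$. By (5) and Step 2, $dV_a^\flat\to0$ in $L^1(D)$. The limit of $V_a^\flat$ is therefore $d\phi_a$ for some $\phi_a\in W^{1,n+4}(D)\subset L^\infty(D)$. By (4) and (5),

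$$\int_W|\nabla\phi_a-V_a|_g^2\,d\mathrm{vol}\le C\int_D|d\phi_a-V_a^\flat|_0^2\,J^{-1}dx\to0 .$$

Let $h_a$ be the $g_i$-harmonic function on $W$ with the boundary values of $\phi_a$. It is uniformly bounded, and

$$\int_W|\nabla(\phi_a-h_a)|^2=\int_W\langle\nabla\phi_a-V_a,\nabla(\phi_a-h_a)\rangle-\int_W(\phi_a-h_a)\operatorname{div}V_a.$$

It follows that $\nabla h_a-V_a\to0$ in $L^2$. By (F2), we obtain a harmonic map $h$ near $y\in X$, with values in $\mathbb R^n$ and with $G(h)=I$.

*Step 4: rigidity.* The map $h$ is 1-Lipschitz near $y$, by (F4). Put $d=d(y,\cdot)$ and $w=|h-h(y)|^2$. Then $\Delta w=2n$ and $|\nabla w|\le2d$. Testing with $(t-d)_+$ for small $t$ gives

$$2n\int(t-d)_+\le2\int_{B_t(y)}d.$$

With $\mathcal V(r)=\mathcal H^n(B_r(y))$, this says $(n+1)\int_0^t\mathcal V\le t\mathcal V(t)$. Bishop–Gromov gives $\mathcal V(r)\ge(r/t)^n\mathcal V(t)$ for $r\le t$, so equality must hold. Since $y$ is regular, $\mathcal V(t)=\omega_nt^n$. Now apply (F4). ∎

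### 3.2 There are no singularities of codimension two

The next lemma adapts the Gauss–Bonnet slicing argument of [CCT].

**Lemma 2.** Let a null sequence converge to $\mathbb R^{n-2}\times C_\beta$, where $C_\beta$ is the flat cone of angle $\beta\in(0,2\pi]$. If $\int|Rm|\to0$ on bounded sets, then $\beta=2\pi$.

*Proof.* Let $P$ be the projection to $\mathbb R^{n-2}$, and let $\rho$ be the distance to the axis. By (F2), there are harmonic maps $b\to P$ on $B_5$ with $G(b)\to I$ in $L^1$.

For each component $h$ of $b$, Bochner's formula gives

$$\int\phi|\nabla^2h|^2\le\tfrac12\int|\Delta\phi|\,\big||\nabla h|^2-1\big|+C\int\phi|Ric|\to0.\tag{6}$$

The same holds for harmonic approximations of local isometric charts off the axis.

*Step 1: the fibres of $b$.* Let $\omega=db_1\wedge\dots\wedge db_{n-2}$, and let $\hat\omega=\omega/|\omega|$ where $\omega\neq0$. The rough Laplacian satisfies $|\Delta\omega|\le C(|Ric|+|\nabla^2b|^2)$. For $w=(|\omega|^2+\tau^2)^{1/2}$ we have

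$$w\Delta w=\langle\omega,\Delta\omega\rangle+|\nabla\omega|^2-|\nabla w|^2\ge\langle\omega,\Delta\omega\rangle+|\omega|^2|\nabla\hat\omega|^2.$$

Divide by $w$, integrate against a cutoff, and let $\tau\to0$. The second fundamental form of the fibres satisfies $|II|\le C|\nabla\hat\omega|$, so

$$\int_{B_3}|\omega||II|^2\le C\int_{B_4}(|\nabla\omega|+|\Delta\omega|)\to0.\tag{7}$$

*Step 2: approximating $\rho^2/2$.* Cover $K=\{|P|\le2,\ 1/2\le\rho\le3\}$ by finitely many small isometric charts $u^\alpha$. Using a partition of unity, write $\rho^2/2=\sum\psi_\alpha\circ u^\alpha$ near $K$, with each $\psi_\alpha$ smooth and compactly supported in the image of its chart.

Put $f=\sum\psi_\alpha\circ u_i^\alpha$ near $K$, where the $u_i^\alpha$ are harmonic approximations. Extend $f$ smoothly so that $f\to\rho^2/2$ uniformly on $B_5$.

Two limit charts differ locally by a rigid motion. After applying this motion, the difference of their approximations tends to $0$ in $C^1$, by (F2). Thus the chain rule and (6) show that near $K$ the gradient $\nabla f$ is bounded and, in $L^2$,

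$$|\nabla f|^2-2f\to0,\qquad\langle\nabla f,\nabla b_j\rangle\to0,\qquad\nabla^2f-\Big(g-\sum db_j^2\Big)\to0.\tag{8}$$

*Step 3: Gauss–Bonnet.* Let $F=(b,f)$, with Jacobian $J_F=\sqrt{\det G(F)}$, and let $Q=\{|z|<1\}\times(1/2,2)$. For almost every $(z,t)\in Q$, the set $\Sigma=\{b=z,\ f\le t\}$ is a compact surface in $B_3$ with smooth boundary $F^{-1}(z,t)$.

By the Gauss equation, (7) and the coarea formula, $\int_\Sigma|K_\Sigma|\to0$ in $L^1(Q)$.

Let $e$ be the unit tangent of $\partial\Sigma$ and $k_g$ its geodesic curvature. Then

$$J_Fk_g=|\omega|\big(\nabla^2f(e,e)+\langle II(e,e),\nabla f\rangle\big).$$

By (7) and (8), both $J_Fk_g-1$ and $J_F^2/2f-1$ tend to $0$ in $L^1(F^{-1}(Q)\cap\{J_F>0\})$. Put $\ell(z,t)=\int_{\partial\Sigma}J_F$. Gauss–Bonnet and the coarea formula give

$$2\pi\chi(\Sigma)-\ell/2t\to0\quad\text{in }L^1(Q).\tag{9}$$

*Step 4: $\ell$ converges strongly.* For $\phi\in C_c^\infty(Q)$, volume convergence and (8) give

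$$\int_Q\phi\,\ell=\int\phi(F)J_F^2\to\int_Q2t\beta\,\phi.$$

Let $Y_j=\sum_l(\operatorname{adj}G(F))_{jl}\nabla F_l$. Then $|\operatorname{div}Y_j|\le C|\nabla^2F|$, so

$$\Big|\int_Q\ell\,\partial_j\phi\Big|=\Big|\int\langle\nabla(\phi\circ F),Y_j\rangle\Big|\le C\|\phi\|_\infty.$$

Thus $\ell$ is bounded in $BV(Q)$, and therefore $\ell\to2t\beta$ in $L^1(Q)$. By (9), integer-valued functions converge in $L^1$ to $\beta/2\pi$. Hence $\beta=2\pi$. ∎

A tangent cone that splits $\mathbb R^{n-2}$ has the form $\mathbb R^{n-2}\times C_\beta$. Indeed, the remaining factor is a two-dimensional $\mathrm{RCD}(0,2)$ cone, and $S=S^{n-2}$ rules out boundary. By a diagonal argument, Lemma 2 applies to such tangent cones at points of $B_1(x)$. Hence $S\cap B_1(x)\subset S^{n-3}$.

Together with Lemma 1, this shows that $R=B_1(x)\setminus S$ is an open flat manifold. It also shows that $Z=S\cap\overline B_{3/4}(x)$ is compact and $\mathcal H^{n-2}(Z)=0$.

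### 3.3 The orbifold chart

*Step 1: almost every flat 2-disc avoids $Z$.* Let $\xi$ be an orthonormal frame of $R$ based in $B_{1/4}(x)$. For $w\in\mathbb R^2\subset\mathbb R^n$, let $\phi_w(\xi)$ be its parallel transport for time $1$ along the geodesic of $R$ with initial velocity $\xi w$. Where defined, $\phi_w$ is injective and preserves the Liouville measure.

Let $T(\xi)$ be the largest radius such that $\phi_w(\xi)$ is defined for all $|w|<T(\xi)$. Fix $a>0$. Cover $Z$ by balls $B_{r_j}(z_j)$ with $r_j<a$ and with $\sum r_j^{n-2}$ arbitrarily small.

Suppose $a\le T(\xi)<1/2$. The map $w\mapsto\exp(\xi w)$ is 1-Lipschitz on the open disc of radius $T(\xi)$, and at some boundary point it tends to a point of $Z$. So for some $j$, it sends a set of area at least $cr_j^2$ into $B_{2r_j}(z_j)$. By Fubini's theorem and invariance of the measure,

$$\operatorname{meas}\{\xi:a\le T(\xi)<1/2\}\le C\sum_jr_j^{-2}\,\mathcal H^n(B_{2r_j}(z_j))\le C\sum_jr_j^{n-2}.$$

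Hence $T\ge1/2$ almost everywhere.

Choose $y\in R\cap B_{c_0}(x)$ at which this holds for almost every frame. Write $\mathbb B_t$ for the ball of radius $t$ about $0$ in $T_yR=\mathbb R^n$, and put $\mathbb B=\mathbb B_{1/2}$. Let $\Omega\subset\mathbb B$ be the open set on which $\exp_y$ is defined in $R$. Then

$$[a,b]\subset\Omega\quad\text{for almost every }(a,b)\in\mathbb B\times\mathbb B.\tag{10}$$

*Step 2: extending the exponential map.* Since $R$ is flat, $\exp_y$ is a local isometry on $\Omega$. By (10), it extends to a 1-Lipschitz map $\pi:\mathbb B\to X$. This map has three properties.

(a) *$\pi$ is a local isometry at every point of $\pi^{-1}(R)$.* For a small ball $O$ about such a point, $O\cap\Omega$ is connected and dense in $O$, by (10). So in a flat chart, $\pi|_O$ is a single rigid motion.

(b) *If a rigid motion $\gamma$ satisfies $\pi\gamma=\pi$ on a nonempty open set, then it does so on all of $\mathbb B\cap\gamma^{-1}\mathbb B$.* Both maps are local isometries on $\Omega\cap\gamma^{-1}\Omega$. By (10), this set is connected and dense in the convex set $\mathbb B\cap\gamma^{-1}\mathbb B$.

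(c) *Let $a\in\Omega$. Almost every $z$ with $|a|+d(\pi a,z)<1/2$ equals $\pi(b')$ for some $b'$ with $|a-b'|=d(\pi a,z)$.* By (F4), a minimizing geodesic from $\pi a$ to $z$ lies in $R$. By (a), it lifts to a straight segment starting at $a$.

By (c) and continuity, $\pi(\mathbb B_t)=B_t(y)$ for $t\le1/4$.

*Step 3: the group.* For $t\le1/4$, let $\mathcal G(t)$ be the set of rigid motions as in (b) with $|\gamma0|<t$. It contains the identity and is closed under inverses. Applying (b) near $0$ gives $\mathcal G(t)\mathcal G(t')\subset\mathcal G(t+t')$ whenever $t+t'\le1/4$.

Any $l$ distinct elements of $\mathcal G(1/4)$ give $l$ distinct preimages in $\mathbb B$ of almost every point of $B_{1/4}(y)$. The area formula gives $l\,v4^{-n}\le\omega_n2^{-n}$. Thus $|\mathcal G(1/4)|\le N$.

Put $t=1/(4N)$. The increasing sets $\mathcal G(t)^j$, $0\le j\le N$, all lie in $\mathcal G(1/4)$. Two consecutive ones must therefore agree. So $\mathcal G(t)$ generates a group $\Gamma\subset\mathcal G(1/4)$.

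We claim that

$$d(\pi a,\pi b)=\min_{\gamma\in\Gamma}|a-\gamma b|\qquad(a,b\in\mathbb B_{t/4}).$$

The inequality $\le$ holds because $\pi$ is 1-Lipschitz. For the converse, take $a\in\Omega$ and almost any $b\in\Omega$. Let $b'$ be given by (c) with $z=\pi b$. By (a), there is a rigid motion $\gamma$ with $\gamma b=b'$ and $\pi\gamma=\pi$ near $b$. Since $|\gamma0|\le|b|+|b'|<t$, we have $\gamma\in\Gamma$. The claim follows by continuity.

Thus $B_{2c_0}(y)$, which contains $B_{c_0}(x)$, is isometric to a ball in $\mathbb R^n/\Gamma$. A finite group of rigid motions has a fixed point, so we may take $\Gamma\subset O(n)$. This proves Theorem C(1). ∎

We will use the classical fact that $O(n)$ has finitely many conjugacy classes of subgroups of order at most $N$.

## 4. Proof of Theorem D

Following an apparent singularity down the scales until curvature appears is an idea of [CD]. We do this along a fibre of a harmonic map, renormalizing by a matrix at each scale as in [CN].

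In this section $m=n-k$, and $P:\mathcal C_\Gamma\to\mathbb R^m$ is the projection. If $m=0$, then $\mathbb R^m$ is a point with counting measure.

Call a harmonic map $h:B_r(x)\to\mathbb R^m$ a *$(\delta,\eta)$-projection* if there is a $\delta r$-Gromov–Hausdorff approximation $\Phi:B_r(x)\to B_r(o)$ with $\Phi(x)=o$ and $|h-P\Phi|\le\eta r$.

**Lemma 3.** There are $\theta,\eta\in(0,1/8)$ such that for every sufficiently small $\delta>0$, some $\kappa>0$ has the following property. Let $(X,\mathcal K)$ be as in Theorem D. Suppose that

$$r\le\kappa,\qquad\int_{B_r(x)}\mathcal K\le\kappa r^{n-2},$$

and that $h$ is a $(\delta,\eta)$-projection on $B_r(x)$. Then there are $x'\in B_{r/4}(x)$ and $T\in GL(m)$ such that $Th$ is a $(\delta,\eta)$-projection on $B_{\theta r}(x')$.

*Proof.* *Step 1: the model.* Let $h$ be harmonic on $B_{c_0/2}(o)$ with $|h-P|\le2\eta$. It lifts to a $\Gamma$-invariant harmonic map on a Euclidean ball. So $|Dh-P|+|D^2h|\le C_0\eta$ on $B_{c_0/4}$, where $C_0=C_0(n,v)$. Put

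$$\theta=\eta=\min\{c_0/16,\ 1/(2C_0)\}.$$

The map $y\mapsto y-h(y)$ sends the closed $2\eta$-ball of the axis $\mathbb R^m$ into itself. By Brouwer's theorem, $h$ has a zero $y_0$ there.

Since $\Gamma$ fixes no nonzero vector of $\mathbb R^k$, invariance gives $Dh(y_0)=LP$, with $\|L-I\|\le1/2$. Taylor's formula gives

$$|L^{-1}h-(P-y_0)|\le C_0\eta\theta^2\le\eta\theta/2\quad\text{on }B_\theta(y_0).\tag{11}$$

*Step 2: two successive limits.* Suppose that no $\kappa$ works for a sequence $\delta_l\to0$. Fix $l$, rescale the counterexamples to $r=1$, and let $\kappa\to0$. We obtain a limit $(X_l,x_l,h_l)$.

By a diagonal argument, Theorem C(1) applies to $X_l$. So $B_{c_0}(x_l)$ is isometric to a ball about some $[y_l]\in\mathbb R^n/\Gamma'$. We may assume that $\Gamma'$ does not depend on $l$.

As $l\to\infty$, the balls $B_1(x_l)$ converge to $B_1(o)$. The maps $h_l$ converge locally uniformly to a map $h_\infty$ with $|h_\infty-P|\le\eta$.

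*Step 3: $X_l$ contains an exact model ball.* We may assume that for each $\gamma\in\Gamma'$, the sequence $|\gamma y_l-y_l|$ is either bounded or tends to infinity. The elements of the first kind form a subgroup $\Gamma''$. Let $\bar y_l$ be the average of the $\Gamma''$-orbit of $y_l$. We may assume $y_l-\bar y_l\to w$.

For large $l$, the unit ball about $[\bar y_l+w]$ in $\mathbb R^n/\Gamma'$ is isometric to the unit ball about $[w]$ in $\mathbb R^n/\Gamma''$. So there are points $x_l'\in X_l$ with $d(x_l,x'_l)\to0$ such that the pointed isometry type of $B_{c_0/2}(x_l')$ does not depend on $l$. This type must equal its limit, $B_{c_0/2}(o)$.

Choose isometries $\iota_l:B_{c_0/2}(o)\to B_{c_0/2}(x_l')$. They subconverge to a self-isometry of the model ball. After composing with its inverse, $h_l\iota_l\to h_\infty$ uniformly.

Fix $l$ large. Then $|h_l\iota_l-P|\le2\eta$, so (11) holds for $h_l\iota_l$. In the counterexamples converging to $X_l$, take $x'\to\iota_l(y_0)$ and $T=L^{-1}$. Since $B_\theta(y_0)$ is a translate of $B_\theta(o)$, the conclusion of the lemma eventually holds for them. This is a contradiction. ∎

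*Proof of Theorem D.* Fix $\delta<1/8$ as in Lemma 3, and much smaller than $d_{GH}(B_1(o),B_1(0^n))$. If $c$ is small, (F2) and compactness provide a $(\delta,\eta/2)$-projection $b$ on $B_r(x)$. It is $C$-Lipschitz on $B_{r/2}(x)$.

For $z\in\mathbb R^m$ with $|z|<\eta r/2$, the map $b-z$ is a $(\delta,\eta)$-projection. Apply Lemma 3 repeatedly. We obtain nested balls $B_j=B_{r_j}(x_j)$ with $r_j=\theta^jr$, and invertible matrices $T_j$ such that $T_j(b-z)$ is a $(\delta,\eta)$-projection on $B_j$. Stop at the first $j$, if any, for which $\int_{B_j}\mathcal K>\kappa r_j^{n-2}$.

The convex hull of the image of a $(\delta,\eta)$-projection contains $0$. So $z$ lies in the convex hull of $b(B_j)$, and hence

$$b(B_j)\subset B_{Cr_j}(z).\tag{12}$$

Suppose the process stops at $j$. Hölder's inequality gives $\int_{B_j}\mathcal K^{k/2}\ge c'r_j^m$. Let $\nu$ be the pushforward under $b$ of $\mathcal K^{k/2}\mathcal H^n|_{B_r(x)}$. By (12), the maximal function of $\nu$ at $z$ is bounded below by a positive constant. The weak $(1,1)$ inequality shows that the set of such $z$ has outer measure at most $C\int_{B_r(x)}\mathcal K^{k/2}$.

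Suppose the process never stops. Then $x_j\to y\in B_{r/2}(x)$, and $b(y)=z$ by (12). The rescaled balls $r_j^{-1}B_j$ contain $y$ and stay a definite distance from the Euclidean ball. So $y\in S$. The set of such $z$ therefore has outer measure at most $C\mathcal H^m(S\cap B_r(x))$.

These two sets cover a ball of radius $\eta r/2$ in $\mathbb R^m$, which proves the theorem. ∎

## 5. Proof of Theorem C(2)

The following cobordism obstruction is familiar for bounded Ricci curvature; compare [CN].

**Lemma 4.** For odd $k$, the cone $\mathbb R^{n-k}\times\mathbb R^k/\{\pm1\}$ is not in $\overline{\mathcal M}$.

*Proof.* The case $k=1$ is excluded by $S=S^{n-2}$. For $k\ge3$, the regular part of the cone is $Y=\mathbb R^{n-k}\times(0,\infty)\times\mathbb{RP}^{k-1}$.

Suppose that $M_i$ converges to the cone. Approximate the first two coordinates uniformly by smooth maps $b_i,\rho_i$ on $B_5$. Near $\{|b_i|\le2,\ 1/2\le\rho_i\le2\}$, approximate the third by a smooth map $\vartheta_i$. Put $\Phi_i=(b_i,\rho_i,\vartheta_i)$.

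Cover this region by finitely many charts $u_i$ from (F3). By (3), each converges to a topological chart $u$ of $Y$. So on balls of a fixed small radius, which are orientable, $\Phi_i$ is uniformly close to the homeomorphism $u^{-1}u_i$. For large $i$ it has degree $\pm1$ on each such ball, at the image of the centre.

This has two consequences. First, the fibres of $\Phi_i$ have small diameter, so $\Phi_i$ has degree one mod $2$. Second, requiring the local degree to be $+1$ identifies the orientation bundle of $M_i$ with the pullback of that of $Y$. Thus $w_1(M_i)=\Phi_i^*w_1(Y)$ on the region.

For generic $(z,t)$ near $(0,1)$, the closed manifold $L=\{b_i=z,\ \rho_i=t\}$ has trivial normal bundle and bounds $\{b_i=z,\ \rho_i\le t\}$. The map $\vartheta_i:L\to\mathbb{RP}^{k-1}$ has odd degree, and $w_1(L)=\vartheta_i^*w_1(\mathbb{RP}^{k-1})$. Since $k-1$ is even, $w_1^{k-1}[L]\ne0$. But the Stiefel–Whitney numbers of a boundary vanish. ∎

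Now, among the elements $\gamma$ in Theorem C(2), choose one whose fixed subspace $V$ has the least codimension $k$. Take a generic point of $V$ lying over the ball. Its stabilizer $\Gamma_0$ fixes $V$ pointwise. By minimality of $k$, it acts freely on the unit sphere of $V^\perp$. So near the image of this point, $X$ is isometric to $\mathbb R^{n-k}\times\mathbb R^k/\Gamma_0$.

If $k$ is odd, each element of $\Gamma_0$ has a real eigenvalue on $V^\perp$. Freeness then forces $\Gamma_0=\{\pm1\}$, contradicting Lemma 4.

If $2\le k\le2s$, Theorem D gives a positive lower bound for $\int|Rm|^{k/2}$ on balls of a fixed small radius in $M_i$. By Hölder's inequality, this contradicts $\int|Rm|^s\to0$.

Hence $k\ge2s+2$. ∎

## 6. Proof of Theorem A

Put $s=\lfloor q\rfloor$ and $L=2/c_0$.

**Lemma 5.** There is $C_1=C_1(n,v)$ such that for all $\tau\in(0,1)$ and $\epsilon>0$, some $\kappa\in(0,1/(2L))$ has the following property. Suppose $M\in\mathcal M$, $t\le\kappa$ and

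$$\int_{B_{Lt}(y)}|Rm|^s\le\kappa t^{n-2s}.\tag{13}$$

Then every $\tau t$-separated subset of $\{r_\epsilon\le\kappa t\}\cap B_t(y)$ has at most $C_1\tau^{2s+2-n}$ points.

*Proof.* Take $C_1=3^nN$. Suppose there are counterexamples with $\kappa\to0$, and rescale them so that $Lt=1$. Theorem C applies to the limit.

By (F3), the separated points converge to $\tau/L$-separated singular points in a closed ball of radius $1/L=c_0/2$. Lift them to a Euclidean ball of the same radius. They lie in at most $N$ subspaces of dimension at most $n-2s-2$. So there are at most $N(3/\tau)^{n-2s-2}$ of them, and none if $n<2s+2$. This is a contradiction. ∎

Since $2s+2>2q$, we can fix $\tau$ with $C_1\tau^{2s+2-2q}\le1/2$. Take $\kappa$ from Lemma 5, and put

$$t_j=\kappa\tau^j,\qquad E_j=\{r_\epsilon\le\kappa t_j\}\cap B_1(x).$$

Choose a $t_j$-separated subset of $E_j$ of maximal cardinality $N_j$. Let $H_j$ be the number of its points at which (13) fails with $t=t_j$.

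The $t_j$-balls about the chosen points cover $E_j$, and $E_j\supset E_{j+1}$. Apply Lemma 5 where (13) holds, and the volume bounds where it fails. This gives

$$N_{j+1}\le C_1\tau^{2s+2-n}N_j+C\tau^{-n}H_j.$$

With $a_j=N_jt_j^{n-2q}$ and $h_j=H_jt_j^{n-2q}$, we get

$$a_0\le C,\qquad a_{j+1}\le\tfrac12a_j+Ch_j,\qquad\operatorname{vol}E_j\le Ca_jt_j^{2q}.\tag{14}$$

Where (13) fails, Hölder's inequality gives $\int_{B_{Lt_j}(y)}|Rm|^q\ge ct_j^{n-2q}$. For fixed $j$, these balls have bounded overlap and lie in $B_2(x)$. So $h_j\le C\mathcal E$, and (14) gives $a_j\le C(1+\mathcal E)$. This proves the first estimate.

Now suppose $q>s$. Let $\mathsf M$ be the maximal function of $|Rm|^s1_{B_2(x)}$ over radii at most $1$. If (13) fails at $y$, then $\mathsf M\ge ct_j^{-2s}$ on $B_{t_j/2}(y)$. For fixed $j$ these balls are disjoint. The maximal theorem in $L^{q/s}$ gives

$$\sum_jh_j\le C\sum_jt_j^{-2q}\operatorname{vol}\{\mathsf M\ge ct_j^{-2s}\}\le C\int\mathsf M^{q/s}\le C\mathcal E.$$

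By (14), $\sum_jt_j^{-2q}\operatorname{vol}E_j\le C(1+\mathcal E)$. This proves the second estimate. ∎

## 7. Proof of Theorem B

**Part 1.** The 1-Lipschitz functions $r_\epsilon$ on $M_i$ subconverge locally uniformly to a function $\bar r$ on $X$. The condition defining $r_\epsilon$ passes to limits, so

$$\bar r\le r_\epsilon\le d(\cdot,S_\epsilon).\tag{15}$$

By volume convergence, both estimates of Theorem A hold for $d(\cdot,S_\epsilon)$ in place of $r_\epsilon$. For non-integer $q$, integrability of $d(\cdot,S_\epsilon)^{-2q}$ gives the bound $o(r^{2q})$.

**Part 2.** We use Anderson's $\epsilon$-regularity theorem [An] in its $L^p$ form ([TZ], [Q, Theorem 2.10]). It gives $\epsilon,r_0>0$, depending on $n,p,v,\lambda$, with the following property. If $r\le r_0$ and $B_r(y)$ is $\epsilon r$-close to a Euclidean ball, then the harmonic radius at $y$ is at least $r/2$.

So the harmonic radius is at least $c\,r_\epsilon$, and $S=S_{\epsilon/2}$. Now apply Theorem A and part 1.

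**Parts 3 and 4.** Let $q>1$. We may assume that

$$|Rm|^qd\mathrm{vol}\rightharpoonup\mu,\qquad|Rm|\,d\mathrm{vol}\rightharpoonup\mathcal K\,d\mathcal H^n,$$

with $\mu(X)\le\Lambda$ and $\mathcal K\in L^q(X)$.

Recall the standard density estimate. If $\nu$ is a finite Borel measure and $\limsup_{r\to0}r^{-m}\nu(B_r(y))\ge t$ on a Borel set $A$, then $\mathcal H^m(A)\le C\nu(A)/t$. It implies that for $\mathcal H^m$-almost every $y$,

$$\limsup_{r\to0}r^{-m}\mu(B_r(y))<\infty,\qquad\lim_{r\to0}r^{-m}\int_{B_r(y)}\mathcal K^q=0.\tag{16}$$

For the second assertion, note that a set of finite $\mathcal H^m$-measure is null for $\mathcal K^q\mathcal H^n$.

*Tangent cones.* Let $y$ satisfy (16). Each tangent cone at $y$ is the limit of a diagonal null sequence. Along this sequence, $Rm$ is locally bounded in $L^q$ and tends to $0$ locally in $L^1$. By interpolation, it tends to $0$ locally in $L^s$, where $s=\lceil q\rceil-1$.

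By Theorem C and scale invariance, the cone is $\mathbb R^n/\Gamma$ with $|\Gamma|\le N$. Every nontrivial element of $\Gamma$ has a fixed subspace of codimension at least $2\lceil q\rceil$. The set of tangent cones at $y$ is connected and, as we have just seen, finite. So the tangent cone is unique.

The points of $\mathbb R^n/\Gamma$ with density $1/|\Gamma|$ are exactly those of $\operatorname{Fix}\Gamma$. So if the cone splits $\mathbb R^j$, then $\dim\operatorname{Fix}\Gamma\ge j$. A singular point satisfying (16) therefore lies in $S^{n-2\lceil q\rceil}$, which is empty if the index is negative. For non-integer $q$ this set is $\mathcal H^m$-null, so $\mathcal H^m(S)=0$.

Now let $q$ be an integer, and let $S^*$ be the set of points of $S\setminus S^{m-1}$ satisfying (16). Then $\mathcal H^m(S\setminus S^*)=0$. At a point of $S^*$, all nontrivial elements of $\Gamma$ have the same $m$-dimensional fixed subspace. So the tangent cone is $\mathcal C_\Gamma$ with $k=2q$.

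*The measure bound.* Let $y\in S^*$. Theorem D, applied on $M_i$, gives $\mu(\overline B_r(y))\ge cr^m$ for all small $r$. The constant is uniform because only finitely many $\Gamma$ occur. The density estimate gives $\mathcal H^m(S)\le C\mu(X)\le C\Lambda$.

*Rectifiability.* If $m=0$, then $S$ is finite. For $m\ge1$ we use the following case of Bate's theorem [Ba, Theorem 1.1]. Let $E$ be a measurable set of finite $\mathcal H^m$-measure in a complete metric space. Suppose that at almost every $y\in E$, the set has positive lower $m$-density and

$$d_{GH}\big(E\cap\overline B_r(y),\overline B_r(0^m)\big)=o(r).$$

Then $E$ is $m$-rectifiable.

Take $E=S^*$ and blow up at $y\in S^*$. Since only finitely many cones occur, $S^*\subset S_\epsilon$ for some fixed $\epsilon$. By (F3), (15) and a diagonal argument, the rescaled sets $S^*$ accumulate only on the axis of $\mathcal C_\Gamma$.

Conversely, let $y_r$ converge under the blow-up to a point of the axis, and fix $t>0$. Theorem D on $X$, together with (16), gives

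$$\mathcal H^m(S^*\cap B_{tr}(y_r))\ge c(tr)^m-o(r^m).$$

So every point of the axis is a limit of points of $S^*$. Taking $y_r=y$ shows that the lower density at $y$ is positive. Bate's theorem now applies. ∎

## 8. Sharpness

**Integer $q$.** For $q\ge2$, let $Y$ be Calabi's Ricci-flat ALE resolution of $\mathbb C^q/\mathbb Z_q$. For $q=1$, let $Y$ be a convex smoothing of a flat two-dimensional cone.

The products $T^{n-2q}\times(Y,i^{-2}g_Y)$ have $Ric\ge0$ and satisfy (1) and (2) uniformly. The singular set of their limit is $T^{n-2q}$. So the exponent $2q$ is optimal, and the second estimate of Theorem A fails for every integer $q$.

**The restriction $q>1$ in B(3).** The product of $T^{n-2}$ with a convex surface having a dense set of vertices is an admissible limit for $q=1$. Its singular set is dense and has infinite $\mathcal H^{n-2}$-measure. This also shows that B(1) must be stated for $S_\epsilon$ and not for $S$.

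**All $q\in(1,n/2)$.** We construct a limit with $\dim_{\mathcal H}S=m=n-2q$.

Put $\ell(t)=1+|\log t|$. Choose a Cantor set $Z\subset T^{n-2}$ of Hausdorff dimension $m$ that is covered by $Ct^{-m}\ell(t)^{-12q-2}$ balls of radius $t$, for every $t\le1$. A homogeneous dyadic construction gives such a set.

On $T^{n-2}\times[0,\infty)$, with coordinates $(z,\rho)$, let $D$ be a regularized distance to $Z\times\{0\}$. Let $D_i\asymp\max(D,1/i)$ be smooth truncations with $|\nabla D_i|+D_i|\nabla^2D_i|\le C$.

Put $s_i=\psi(D_i)$, where $\psi$ is smooth, positive and nondecreasing, equals $t\ell(t)^{-6}$ for small $t$, and is constant for large $t$. Let $F$ be smooth and concave, with $F(t)=t$ for $t\le1$ and $F'(t)=1/2$ for $t\ge2$. On $T^{n-2}\times\mathbb R^2$ define

$$g_i=dz^2+d\rho^2+\varphi^2d\vartheta^2,\qquad\varphi=s_iF(\rho/s_i).$$

These metrics are smooth. Since $\rho/2\le\varphi\le\rho$, they are uniformly bi-Lipschitz to the flat metric. They therefore satisfy (1) and uniform Gaussian heat kernel bounds.

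The only nonzero curvature components are those of $-\nabla^2\varphi/\varphi$. With $t=\rho/s_i$,

$$\nabla^2\varphi=s_i^{-1}F''(t)(d\rho-t\,ds_i)^2+(F(t)-tF'(t))\nabla^2s_i.$$

The first term is nonpositive, and both terms vanish for $\rho\le s_i$. So the curvature is supported in a fixed compact set, and

$$|Rm|\le Cs_i^{-2},\qquad Ric_-\le C\rho^{-2}\ell(\rho)^{-6}.$$

Summing the first bound over the regions $D\asymp2^{-j}$ gives

$$\int|Rm|^q\le C+C\sum_j j^{12q}\,j^{-12q-2}\le C.$$

For the second bound, integrate out $z$ in the Gaussian estimate and split the integral at $\rho=\sqrt t$. This gives $\int H(t,x,\cdot)Ric_-\le Ct^{-1}\ell(t)^{-5}$. Hence $k_t\le C\ell(t)^{-4}$, which is a strong Kato bound.

Finally, $\psi(t)/t\to0$ as $t\to0$. So under blow-up of the limit at a point of $Z$, we have $\varphi/\rho\to1/2$ locally uniformly off the axis. The tangent cone there is $\mathbb R^{n-2}\times\mathbb R^2/\{\pm1\}$. Thus $Z\subset S$, and Theorem B gives $\dim_{\mathcal H}S=n-2q$.
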